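\documentclass{amsart}
\usepackage[top=1in,bottom=1in,left=1.3in,right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\EE}{\mathsf E}
\newcommand{\nn}{\mathbf n}
\newcommand{\ww}{\mathbf w}
\newcommand{\UU}{\mathbf U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\Lam}{\Lambda}
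\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}

\title[Stable blowup for the defocusing wave equation]{Stable blowup for the defocusing nonlinear wave equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that blowup for the defocusing pure power wave equation can survive all small perturbations of the data. Let $p$ be a large odd power and let the dimension be large in terms of $p$. For fields with at least four real components, the blowup data contain a nonempty open set. For real-valued and complex-valued fields, the same holds among the data that are odd under one fixed orthogonal involution.

We construct discretely self-similar profiles whose perturbations all grow more slowly than the translation modes. We then show that such a profile yields an open set of blowup data in higher dimensions, because the position of the singularity in the added variables can be chosen to cancel every other unstable mode. The proof uses no computer assistance.
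\end{abstract}

\maketitle

\section{Introduction}

We consider the defocusing wave equation
\begin{equation}\label{eq:wave}
\pa_{tt}w=\Delta w-F(w),\qquad F(w)=|w|^{p-1}w,
\end{equation}
where $w:\R\times\R^d\to\R^m$ and $p\ge3$ is odd. The cases $m=1$ and $m=2$ are the real-valued and complex-valued equations. Data in $H^s\times H^{s-1}$ with $s>d/2$ generate a unique maximal solution, which continues as long as it stays bounded \cite{Sogge}. We say that the data \emph{blow up} if the forward lifespan is finite. The energy
\[
\int_{\R^d}\tfrac12|\pa_tw|^2+\tfrac12|\na w|^2+\tfrac1{p+1}|w|^{p+1}\,dx
\]
is conserved, and the equation is invariant under $w\mapsto\lambda^{\alpha}w(\lambda t,\lambda x)$, where $\alpha=\frac2{p-1}$. The critical regularity is $s_c=\frac d2-\alpha$. Solutions are global when $s_c\le1$ \cite{Jorgens,Grillakis,ShatahStruwe}.

In the supercritical range $s_c>1$, Tao \cite{Tao1} obtained blowup for systems with a specially designed potential. For \eqref{eq:wave} itself, Shao, Wei, and Zhang \cite{SWZ1,SWZ2} adapted the front compression mechanism of Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}. They proved complex-valued blowup for $d=4$, $p\ge29$ and for $d\ge5$, $p\ge17$. Buckmaster and Chen \cite{BC} reached $(d,p)=(4,7)$. Real-valued blowup was then proved by Cadiot, Ionescu, and Palasek \cite{CIP} for $(d,p)=(9,3),(7,5),(6,7)$ and higher dimensions, and by Shao, Wei, and Zhang \cite{SWZ3} for $d\ge4$ and large $p$.

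Each of these works selects its data. They leave open the possibility that blowup for \eqref{eq:wave} is exceptional, so that generic smooth data still have global solutions. The question of larger classes of blowup data is raised in \cite{SWZ2}, and that of stability in \cite{CIP}. This is the question we address.

\subsection{Self-similar ansatz}\label{sec:ansatz}

Let $\cC=\{(t,x):|x|\le-t\}$ be the closed backward light cone. Since $F$ is odd, the map
\begin{equation}\label{eq:R}
(\cR_\Lam w)(t,x)=-\Lam^{-\alpha}w(t/\Lam,x/\Lam)
\end{equation}
sends solutions to solutions. A \emph{profile} is a nonzero solution $U\in C^\infty(\cC\setminus\{0\})$ such that $\cR_\Lam U=U$ for some $\Lam>1$. It is smooth up to the lateral boundary and unbounded at the vertex.

Fix $R>0$. We write $w[t]$ for the restriction of $(w,\pa_tw)(t)$ to the ball $B_{|t|}$. For integer $s$, we set $\cH^s=H^s(B_R)\times H^{s-1}(B_R)$, with norm $\|\cdot\|_s$. A profile gives a fixed point $\UU=U[-R]$ of the \emph{period map}
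\[
\cM_\Lam:\ w[-R]\longmapsto(\cR_\Lam w)[-R].
\]
We call the eigenvalues of $\cL=D\cM_\Lam(\UU)$ \emph{multipliers}. Every nonzero translation mode $\pa_eU$, $e\in\R^{1+d}$, has multiplier $\Lam$.

Our profiles come from the following heuristic. Take a free wave $\Psi$, proportional to $e^t$, such that $\max_\cC|\Psi|=1$ is attained along a $k$-dimensional submanifold of the lateral boundary. For large $p$, the source $F(\Psi)$ is concentrated near this submanifold and is proportional to $e^{pt}$. It emits a wave of size $p^{-3/2}$. This wave follows the generators of the cone and gains a factor $p^{k/2}$ by focusing at the vertex. If $k=3$, it arrives with size one, although it is too small to alter the source that emits it. For suitable $\Psi$, the emitted wave is a multiple of $-\Psi(pt,px)$, and the process repeats with $\Lam\approx p$.

\subsection{Main results}

We treat two settings in parallel.
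\begin{itemize}
\item[(V)] $m\ge4$, and every function is \emph{admissible}.
\item[(S)] $m\ge1$, and $w$ is \emph{admissible} if $w(t,-x',x'')=-w(t,x',x'')$, where $x=(x',x'')\in\R^4\times\R^{d-4}$.
\end{itemize}
Admissibility is preserved by \eqref{eq:wave}. The main result is the following.

\begin{thm}\label{thm:main}
Fix $m$ and one of the settings \textup{(V)}, \textup{(S)}. For every sufficiently large odd $p$ there is $d(p)$ with the following property. Let $d\ge d(p)$ and $s=2d+3$. Then there are admissible data $\ww_*\in C_c^\infty(\R^d;\R^m)^2$, a ball $B$ centered at the origin, and $\varepsilon_*>0$ such that all admissible data $\ww\in H^s\times H^{s-1}(\R^d)$ with
\[
\|\ww-\ww_*\|_{H^s\times H^{s-1}(B)}<\varepsilon_*
\]
blow up in finite time.
\end{thm}

Thus, for $\mathbb C^2$-valued fields, the blowup set has nonempty interior. For real-valued and complex-valued fields, it has nonempty interior among the data that are odd in $x'$. To our knowledge, this is the first open set of blowup data for a defocusing wave equation with a pure power nonlinearity. Theorem \ref{thm:main} follows from two results.

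\begin{thm}\label{thm:profile}
Let $D=5$ in setting \textup{(V)} and $D=9$ in setting \textup{(S)}. There is $R>0$ such that, for every sufficiently large odd $p$, equation \eqref{eq:wave} in $\R^{1+D}$ has an admissible profile $U$ with $\Lam=p(1+o(1))$ and with the following property.
\begin{itemize}
\item[(P)] Every smooth admissible generalized eigenvector of $\cL$ whose multiplier satisfies $|\mu|\ge\Lam$ is a complex linear combination of the modes $(\pa_eU)[-R]$. Here $e$ ranges over all vectors in \textup{(V)}, and over those with no $x'$-component in \textup{(S)}.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:lift}
Let $p\ge3$ be odd, and let $U$ be an admissible profile in some dimension $D$ with property \textup{(P)}. Let $N$ be the number of admissible multipliers with $1\le|\mu|<\Lam$, counted with algebraic multiplicity. Then $N$ is finite, and the conclusion of Theorem \ref{thm:main} holds for every $d\ge D+N$.
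\end{thm}

We record two consequences.

\begin{cor}\label{cor:main}
Let $m,p,d,s$ be as in Theorem \ref{thm:main}.

\textup{(a)} Every admissible $C_c^\infty$ datum is a limit, in $H^\nu\times H^{\nu-1}$ for all $1\le\nu<s_c$, of $C_c^\infty$ data lying in the $H^s\times H^{s-1}$ interior of the admissible blowup set.

\textup{(b)} Let $s'\ge s$. For every Gaussian measure of full support on the admissible data in $H^{s'}\times H^{s'-1}$, blowup has positive probability.
\end{cor}

\begin{remark}\label{rem:limits}
The result has three limitations. First, $p$ and $d$ are large and not explicit; in particular, we prove nothing about $d=3$. Second, we do not obtain an open set for $m\le3$ without the parity condition. For our scalar profile, dropping that condition produces one multiplier larger than $\Lam$; see Remark \ref{rem:bad}. Third, for each datum we find a backward cone in which the solution converges to a Poincar\'e transform of $U$, but we do not claim that its vertex is the first singular point.
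\end{remark}

\subsection{Comparison with the methods in existing works}

The constructions in \cite{SWZ2,BC,SWZ3} start from imploding solutions of the relativistic Euler equations, and the nonlinearity is strong throughout the cone. Here it is perturbative, and no fluid equation appears. Discretely self-similar solutions of defocusing wave equations were used in \cite{Tao1}, and those of \cite{CIP} are found by a computer-assisted argument. The idea of a cascade in which each scale emits a wave that focuses at the next one is taken from Tao \cite{Tao2}, who designs a non-Hamiltonian nonlinearity to produce it. In our case the large power does this for the given equation.

Stability of self-similar blowup is usually proved by excluding all unstable modes except those generated by symmetries, as in Donninger and Sch\"orkhuber \cite{DS}. We use the same decomposition of the linearized flow into a decaying free part and a compact part. However, we allow any finite number of unstable modes and only require that they grow more slowly than translations. Extending a self-similar profile by dummy variables is a known device; see \cite{MRS} for a finite-codimension result for the heat equation. The new point in Theorem \ref{thm:lift} is to use these variables as shooting parameters, which removes the codimension.

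\subsection{Related results}

For the defocusing Schr\"odinger equation, \cite{MRRS} gives blowup for a finite-codimensional family of radial data, and \cite{BCGS} gives blowup in dimensions three, four, and five. An open set of blowup data on $\mathbb T^{12}$, for a large odd power, is constructed in \cite{OpenAI}. That work also draws the consequence for Gaussian data which we imitate in Corollary \ref{cor:main}(b). We use none of these results.

\section{The model wave and the limit operator}\label{sec:model}

Until Section \ref{sec:proof}, we work in $\R^{1+D}$, with $D$ as in Theorem \ref{thm:profile}. We write $\cC_R=\cC\cap\{t\ge-R\}$ and $\Box=\pa_{tt}-\Delta$. The symbol $\na$ is the spatial gradient, and $\hat w=w/|w|$. We identify a free wave on $\cC_R$ with its data at $t=-R$.

A constant is \emph{absolute} if it is independent of $R$ and $p$. Constants in $\les$ and $O(\cdot)$, and the small constant $c>0$, may depend on $m$ and $R$ but not on $p$. The symbol $o(1)$ refers to $p\to\infty$.

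\subsection{The model wave}

We define a set $\Gamma\subset S^{D-1}$, a map $\nn:\Gamma\to\R^m$, a group $G\subset O(D)$, and a class of \emph{equivariant} functions.

In (V), write $x=(x_1,z)\in\R^4\times\R$. Let $\Gamma$ be the unit sphere of the $x_1$-space, let $\nn(\theta)=\theta\in\R^4\subset\R^m$, and let $G=O(4)\times\{\pm1\}$. A function is equivariant if it is $\R^4$-valued and $w(t,Ax_1,\pm z)=Aw(t,x_1,z)$ for all $A\in O(4)$.

In (S), write $x=(x_1,x_2,z)\in\R^4\times\R^4\times\R$, with $x'=(x_1-x_2)/\sqrt2$. The involution becomes the swap $\varsigma$ of $x_1$ and $x_2$. Let $\Gamma$ be the union of the unit spheres of the $x_1$-space and the $x_2$-space. Let $\nn=1$ on the first and $\nn=-1$ on the second, where $\R\subset\R^m$. The group $G$ is generated by $O(4)\times O(4)\times\{\pm1\}$ and $\varsigma$. A function is equivariant if it is real-valued, invariant under the former group, and odd under $\varsigma$.

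In both settings, $\Gamma$ is three-dimensional and $G$ acts transitively on it. Equivariant functions are admissible and vanish at $x=0$. Let $\sigma$ be the invariant probability measure on $\Gamma$, and define the free waves
\begin{equation}\label{eq:J}
\cJ f(t,x)=c_0\int_\Gamma e^{t+x\cdot\theta}f(\theta)\nn(\theta)\,d\sigma(\theta),\qquad \Psi=\cJ1,
\end{equation}
where $c_0>0$ is fixed by $\max_\cC|\Psi|=1$.

We use the Funk--Hecke formula on $S^3$. For a spherical harmonic $Y$ of degree $l$, the average of $e^{x\cdot\theta}Y(\theta)$ over $\theta\in S^3$ equals $i_l(|x|)Y(x/|x|)$, where $i_l(r)=2I_{l+1}(r)/r$ and $I_\nu$ is the modified Bessel function. The standard properties of $I_\nu$ give, for $r>0$,
\begin{equation}\label{eq:bessel}
\begin{gathered}
i_0>i_1>i_2>\dots>0,\qquad i_l\to0\ \ (l\to\infty),\qquad i_l'=\tfrac{l+2}{2l+2}\,i_{l+1}+\tfrac{l}{2l+2}\,i_{l-1},\\
i_l''+\tfrac3r\,i_l'-\tfrac{l(l+2)}{r^2}\,i_l=i_l,\qquad i_0=1+\tfrac{r^2}8+\cdots,\qquad i_1=i_0'=\tfrac r4+\tfrac{r^3}{48}+\cdots.
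\end{gathered}
\end{equation}
The nonzero Taylor coefficients are positive, and $e^{-r}i_l(r)\to0$ as $r\to\infty$.

\begin{lem}\label{lem:max}
There are absolute constants $r_*,\rho_0,\eta_0,c_1,c_2>0$ with the following properties. The maximum of $|\Psi|$ on $\cC$ is attained exactly at the points $Y_\theta=(-r_*,r_*\theta)$, $\theta\in\Gamma$. Let
\[
\cN=\{(t,x)\in\cC:\ |t|-|x|\le\rho_0,\ \dist(x,r_*\Gamma)\le\rho_0\},\qquad \rho_0\le\min(1,r_*)/10 .
\]
Suppose that $R\ge r_*+2$, that $\psi$ is equivariant, and that $\|\psi-\Psi\|_{C^2(\cC_R)}\le\eta_0$.

\textup{(a)} The maximum $\mm$ of $|\psi|$ is attained exactly at the points $(-r,r\theta)$, $\theta\in\Gamma$, for one number $r$. At these points
\[
\hat\psi=\nn(\theta),\qquad \na_{t,x}\log|\psi|=a\,(1,\theta).
\]
The numbers $(\mm,a,r)$ depend continuously on $\psi$ and equal $(1,1,r_*)$ at $\psi=\Psi$. Also $|\mm-1|,|a-1|\le\frac14$ and $|r-r_*|\le\rho_0/2$.

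\textup{(b)} Let $\omega(t,x)=|t|-|x|+\dist(x,r\Gamma)^2$. Then
\[
e^{-\omega/c_1}\le|\psi|/\mm\le e^{-c_1\omega}\ \text{ in }\cN,\qquad |\psi|/\mm\le1-c_2\ \text{ in }\cC_R\setminus\cN .
\]
\end{lem}

\begin{proof}
We have
\[
\Psi=c_0e^ti_1(|x_1|)\frac{x_1}{|x_1|}\ \text{ in (V)},\qquad
\Psi=\frac{c_0}2e^t\big(i_0(|x_1|)-i_0(|x_2|)\big)\ \text{ in (S)}.
\]
Put $g=i_1$ in (V) and $g=i_0-1$ in (S). The positive function $e^{-r}g(r)$ tends to zero at $0$ and at $\infty$. At a critical point we have $g'=g$, and the second derivative has the sign of $g''-g$.

In (V), the inequality $rg'>g$ forces $r>1$ at such a point, so $g''-g=3r^{-2}(1-r)g<0$. In (S), the inequality $rg'>2g$ forces $r>2$, so
\[
g''-g=1-\tfrac3r\,i_1<1-\tfrac34-\tfrac{r^2}{16}<0 .
\]
Hence $e^{-r}g$ has a single critical point $r_*$, which is a nondegenerate maximum. Let $\varrho=|x_1|$ in (V) and $\varrho=\max(|x_1|,|x_2|)$ in (S). On $\cC$ we have
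\[
|\Psi|\le e^{-(|t|-|x|)}\,e^{-(|x|-\varrho)}\,\frac{e^{-\varrho}g(\varrho)}{e^{-r_*}g(r_*)} .
\]
This identifies the maxima and shows that $\Psi\to0$ at infinity in $\cC$. It also shows that the Hessian of $\log|\Psi(-|x|,x)|$ is negative definite on the normal spaces of $r_*\Gamma$.

The normal space at $r_*\theta$ is $\R\theta\oplus V^\perp$, where $V$ is the four-dimensional coordinate space containing $\theta$. Choose $\rho_0$ and then $\eta_0$ small. The function $\ell(x)=\log|\psi(-|x|,x)|$ is then uniformly concave on each normal disc. It is even in the $V^\perp$ variables, because that reflection belongs to $G$. So its maximum on the disc is at a point $r\theta$, and $r$ is independent of $\theta$ by transitivity. The equation $\na\ell=0$ gives the form of the gradient, and equivariance gives $\hat\psi=\nn$. Finally, $\pa_t\log|\psi|$ is close to $1$ on $\cN$. The remaining claims follow.
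\end{proof}

Since $\big||x|-r\big|\le\dist(x,r\Gamma)$, we also have
\begin{equation}\label{eq:omega}
(|t|-r)^2\le2\omega\quad\text{in }\cN .
\end{equation}

\subsection{The limit operator}

For a free wave $v$, put $(\ev v)(\theta)=\nn(\theta)\cdot v(Y_\theta)$. Define
\[
\cW=\cJ\circ\ev,\qquad W=\ev\circ\cJ .
\]
The operator $W$ on $L^2(\Gamma)$ is compact and self-adjoint. Its kernel is $c_0e^{r_*(\theta\cdot\theta'-1)}\,\nn(\theta)\cdot\nn(\theta')$. In setting (S), admissible $v$ correspond to functions with $f\circ\varsigma=f$, and we restrict $W$ to these.

\begin{lem}\label{lem:W}
The eigenvalue $1$ of $W$ has multiplicity five, and the rest of the spectrum lies in $[0,\varrho_0)$ for some $\varrho_0<1$.
\end{lem}

\begin{proof}
All Bessel functions are evaluated at $r_*$. In (V), the kernel is a multiple of $\pa_re^{r\theta\cdot\theta'}$, so $W$ acts on harmonics of degree $l$ by $i_l'/i_1$. This equals $1$ for $l=0$, since $i_0'=i_1$. It equals $1$ for $l=1$, since $g'(r_*)=g(r_*)$. For $l\ge2$, \eqref{eq:bessel} gives $0<i_l'<i_{l-1}\le i_1$.

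In (S), we have $W1=1$. On harmonics of degree $l\ge1$, the two spheres decouple and $W$ acts by $i_l/(i_0-1)=i_l/i_1$. This equals $1$ for $l=1$ and lies in $(0,1)$ for $l\ge2$. The condition $f\circ\varsigma=f$ leaves one copy of each harmonic.

In both settings, the eigenspace for $1$ consists of degrees $0$ and $1$ on $S^3$, which has dimension five.
\end{proof}

\begin{remark}\label{rem:bad}
In (S), the function $f=\nn$ is odd under $\varsigma$, and $W\nn=\frac{i_0+1}{i_0-1}\nn$. This eigenvalue exceeds $1$. It is the only reason for the parity condition in Theorem \ref{thm:main}.
\end{remark}

\subsection{Outline of the proof}

In Section \ref{sec:period}, we solve \eqref{eq:wave} over one period for data near $\Psi$. In Section \ref{sec:profile}, we obtain the profile from Schauder's theorem. In Section \ref{sec:spec}, we show that $\Lam^{-1}\cL$ is close to $\cW$ in operator norm, which gives (P). In Section \ref{sec:proof}, we prove Theorem \ref{thm:lift} by a transversality argument. Two linear estimates are proved in Appendix \ref{app:est}.

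\section{Estimates over one period}\label{sec:period}

The explicit solution formula gives sharp pointwise bounds but loses derivatives. The energy inequality loses no derivatives but is not sharp in $p$. We combine the two by interpolating at a very high order $K$.

\subsection{Norms}

Set
\[
h=\frac1p,\quad \kappa=\frac{D-1}2,\quad K_0=D+4,\quad J=K_0+\kappa+1,\quad K=K_0+20D(J+D),
\]
and
\[
\|g\|_*=\|g\|_{K_0}+p^{-D}\|g\|_K,\qquad \|f\|_{H^j_h}^2=\sum_{i\le j}\|(h\na)^if\|_{L^2(B_{|t|})}^2 .
\]
Let $v_L$ be the free wave with data $g$. Extension to $\R^D$, the energy inequality, interpolation, and Sobolev embedding give, for $j\le J$,
\begin{equation}\label{eq:lin}
\|v_L\|_{C^2(\cC_R)}\les\|g\|_{K_0},\qquad |\na^jv_L|\les p^{1/10}\|g\|_*,\qquad \|v_L(t)\|_{H^K_h}\les\|g\|_* .
\end{equation}

For a function $\phi$ on $\cC_R\cap\{t\le T\}$, with $T\le-R/(2p)$, put
\[
[\phi]_0=\sup\,(1+p|t|)^{3/2}|\phi|,\qquad [\phi]_K=\sup_t\|h\na_{t,x}\phi(t)\|_{H_h^{K-1}},\qquad [\phi]=[\phi]_0+[\phi]_K .
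\]
The slices have radius at least $h$. On them, the Gagliardo--Nirenberg inequality reads
\[
\|(h\na)^j\phi\|_\infty\les\|\phi\|_\infty+\|\phi\|_\infty^{1-\vartheta}\big(h^{-D/2}\|(h\na)^K\phi\|_2\big)^{\vartheta},\qquad \vartheta=\frac j{K-D/2}.
\]
For $j\le J$, we have $\vartheta(D+3)/2\le\frac1{10}$. Therefore
\begin{equation}\label{eq:GN}
|(h\na)^j\phi|\les p^{1/10}(1+p|t|)^{-3/2}[\phi],\qquad j\le J .
\end{equation}
We also have $\|\phi(t)\|_{H_h^K}\les[\phi]$. If $\Lam\in[p/2,2p]$ and $T\ge-R/\Lam$, then by scaling
\begin{equation}\label{eq:top}
\|(\cR_\Lam\phi)[-R]\|_K\les p^{D/2}[\phi].
\end{equation}

Let $\cS_\Lam g=(\cR_\Lam v_L)[-R]$ be the period map of the free equation. The next lemma holds in every dimension.

\begin{lem}\label{lem:free}
Let $s>d/2$ be an integer and $\Lam\ge1$. Then $\|\cS_\Lam g\|_s\le C\Lam^{-\alpha}\|g\|_s$. If $s>d/2+1$ and $v_L(0,0)=0$, then $\|\cS_\Lam g\|_s\le C\Lam^{-1}\|g\|_s$. The constant $C$ depends only on $d,s,R$.
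\end{lem}

\subsection{The retarded solution}

Let $\EE f$ solve $\Box\EE f=f$ with zero data at $t=-R$. Since $D$ is odd, the formula of spherical means \cite[Section 2.4]{Evans} gives
\begin{equation}\label{eq:kirch}
\EE f(t,x)=\sum_{j=0}^{\kappa-1}b_j\int_0^{t+R}s^{j+1}\int_{S^{D-1}}\big((\theta\cdot\na)^jf\big)(t-s,x+s\theta)\,d\theta\,ds,\qquad b_{\kappa-1}>0 .
\end{equation}
The function $\pa_t\EE f$ is given by a similar sum of terms $s^j(\theta\cdot\na)^jf$ with $j\le\kappa$. Its top coefficient is again $b_{\kappa-1}$. The energy inequality in the cone gives
\begin{equation}\label{eq:energy}
[\EE f]_K\les h\int\|f(t)\|_{H_h^{K-1}}\,dt .
\end{equation}

\begin{lem}\label{lem:kernel}
Let $\omega$ be as in Lemma \ref{lem:max}, and let $i\le K_0+1$. Suppose that
\[
|\na^jf|\le p^j\big(\mathbf 1_\cN e^{-c_1p\omega}+e^{-cp}\big)\qquad\text{for } j\le i+\kappa .
\]
Then, for large $p$ and an absolute constant $C_0$,
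\[
|\na^i\EE f|+h|\na^i\pa_t\EE f|\le C_0\,p^i(1+p|t|)^{-3/2}.
\]
\end{lem}

For $\psi$ as in Lemma \ref{lem:max}, define a measure on $\{(s,\theta):(-s,s\theta)\in\cN\}$ and two numbers by
\[
d\mu_\psi=b_{\kappa-1}\,p^{\kappa-1}s^\kappa\Big(\frac{|\psi(-s,s\theta)|}{\mm}\Big)^p d\theta\,ds,\qquad
\mathsf B=\frac{a^{\kappa-1}}{c_0}\int d\mu_\psi,\qquad \Lam=ap .
\]
The set $r\Gamma$ has codimension $D-3=2(\kappa-1)$ in $\R^D$. By Lemma \ref{lem:max}(b), $\mathsf B$ is therefore bounded above and below by positive absolute constants. For $\beta\in[\frac12,2]$, set
\begin{equation}\label{eq:lambda}
\lambda=\mm^{-1}(\beta/\mathsf B)^{1/p},\qquad u_L=\lambda\psi .
\end{equation}
Thus $\max|u_L|^p=\beta/\mathsf B$, and $\lambda\in[\frac12,2]$ for large $p$.

\begin{lem}\label{lem:laplace}
Let $q:\cN\to\R^m$ be bounded and Lipschitz, uniformly in $p$. Suppose that, for $j\le J$ and $t\le-R/\Lam$,
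\begin{equation}\label{eq:source}
\begin{aligned}
\na^jf&=p^j|u_L|^p\big((\na\log|\psi|)^{\otimes j}\otimes q+O(p^{-2/5})\big)&&\text{in }\cN,\\
|\na^jf|&\le e^{-cp}&&\text{outside }\cN.
\end{aligned}
\end{equation}
Then, uniformly in $\psi,\beta,q$,
\[
\Big\|-\cR_\Lam\EE f-\beta c_0\int_\Gamma e^{t+x\cdot\theta}q(-r,r\theta)\,d\sigma(\theta)\Big\|_{K_0}=o(1),
\]
where both functions stand for their data at $t=-R$.
\end{lem}

\begin{proof}
Let $X=(t,x)$ with $t=-R$, and evaluate \eqref{eq:kirch} at $X/\Lam$. The integration point is $Y+X/\Lam$, with $Y=(-s,s\theta)$. In $\cN$ we have $s\asymp1$. By the bound \eqref{eq:Q} proved for Lemma \ref{lem:kernel}, the terms with $j<\kappa-1$ and the errors in \eqref{eq:source} contribute $o(1)$. Taylor's formula gives
\[
|u_L(Y+X/\Lam)|^p=|u_L(Y)|^p\exp\big(a^{-1}X\cdot\na_{t,x}\log|\psi|(Y)\big)\,(1+O(h)).
\]
The region near the inner edge of $\cN$ contributes $O(e^{-cp})$. It follows that
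\[
\EE f(X/\Lam)=\frac\beta{\mathsf B}\int(\theta\cdot\na\log|\psi|)^{\kappa-1}\exp\big(a^{-1}X\cdot\na_{t,x}\log|\psi|\big)\,q\,d\mu_\psi+o(1).
\]
The integrand is uniformly Lipschitz, and $\mu_\psi$ is concentrated at distance $O(p^{-1/2})$ from $\{s=r,\ \theta\in\Gamma\}$. We may therefore replace the integrand by its value at the nearest point of that set. By Lemma \ref{lem:max}(a), this value is $a^{\kappa-1}e^{t+x\cdot\theta}q(-r,r\theta)$. The image of $\mu_\psi$ on $\Gamma$ is $G$-invariant, so it is a multiple of $\sigma$. The definition of $\mathsf B$ and $\Lam^{-\alpha}\to1$ now give the claim for the first component, in the uniform norm.

For $\Lam^{-1}\pa_t\EE f$, the computation is the same, with an extra factor $p\,\Lam^{-1}\theta\cdot\na\log|\psi|$ that equals $1$ on the limit set. Finally, Lemma \ref{lem:kernel} bounds both rescaled components in $C^{K_0+1}$. Interpolation gives convergence in $\cH^{K_0}$.
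\end{proof}

\subsection{The nonlinear problem}

Let $C_1$ be an absolute constant such that
\[
2C_0\,\frac\beta{\mathsf B}\,\big(1+|\na\log|\psi||\big)^{\kappa}\le C_1\quad\text{in }\cN
\]
for all $\psi$ and $\beta$ as above. We now fix $R\ge r_*+2$ so large that
\begin{equation}\label{eq:Rchoice}
2C_1(R/2)^{-3/2}\le c_2/4 .
\end{equation}
Next, choose $\eta>0$ so small that $\|\psi-\Psi\|_{K_0}\le\eta$ implies $\|\psi-\Psi\|_{C^2(\cC_R)}\le\eta_0$ for free waves. Define
\[
\cK=\{\text{equivariant free waves }\psi:\ \|\psi-\Psi\|_{K_0}\le\eta,\ \|\psi\|_K\le p^D\}.
\]

\begin{prop}\label{prop:period}
Let $p$ be large, $\psi\in\cK$, and $\beta\in[\frac12,2]$. The solution $u$ of \eqref{eq:wave} with the data of $u_L$ exists in $\cC_R\cap\{t\le-R/(2p)\}$, and $\phi=u-u_L$ satisfies
\begin{equation}\label{eq:boot}
[\phi]_0\le2C_1,\qquad[\phi]_K\le1 .
\end{equation}
Moreover, uniformly in $\psi$ and $\beta$,
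\begin{equation}\label{eq:out}
\|\cM_\Lam(\lambda\psi)-\beta\Psi\|_{K_0}=o(1),\qquad\|\cM_\Lam(\lambda\psi)\|_K\le\tfrac12p^D .
\end{equation}
\end{prop}

\begin{proof}
We have $\phi=-\EE F(u)$. Assume \eqref{eq:boot} up to some time $T\le-R/(2p)$. We improve both bounds.

\smallskip\noindent\textbf{Pointwise estimate of the source.}
Outside $\cN$, Lemma \ref{lem:max}(b) and \eqref{eq:Rchoice} give $|u|\le1-c_2/2$. By \eqref{eq:lin} and \eqref{eq:GN}, the derivatives of $u$ of order at most $J$ are bounded by a power of $p$. Hence $|\na^jF(u)|\le e^{-cp}$ there, for $j\le J$.

In $\cN$ we have $|t|\asymp1$, so \eqref{eq:GN} gives $p|(h\na)^j\phi|\les p^{-2/5}$ for $0\le j\le J$. Write $F(u)=e^{p\log|u|}\hat u$. Together with \eqref{eq:lin}, this bound yields
\begin{equation}\label{eq:logs}
\begin{gathered}
|u|^p=|u_L|^p(1+O(p^{-2/5})),\qquad \na\log|u|=\na\log|\psi|+O(p^{-2/5}),\qquad \hat u=\hat\psi+O(p^{-2/5}),\\
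p(h\na)^j\log|u|=O(p^{-2/5})\ \ (2\le j\le J),\qquad (h\na)^j\hat u=O(p^{-2/5})\ \ (1\le j\le J).
\end{gathered}
\end{equation}
Thus $f=F(u)$ satisfies \eqref{eq:source} with $q=\hat\psi$. Lemma \ref{lem:kernel} and the choice of $C_1$ give $[\phi]_0\le C_1$ for large $p$.

\smallskip\noindent\textbf{Estimate at the top order.}
Cover the slice at time $t$, with bounded overlap, by sets $Q=B_{|t|}\cap B(x_0,h)$ with $x_0\in B_{|t|}$. After scaling by $p$, these are convex sets of bounded diameter that contain a ball of fixed radius. So the Moser estimates \cite[Chapter 13]{Taylor} hold on them with uniform constants.

Suppose first that $\{t\}\times Q\subset\cN$. Write $u=u(t,x_0)+h\zeta$ on $Q$. Then $|\zeta|\les1$. On bounded sets, the map $\zeta\mapsto F(u(t,x_0)+h\zeta)$ and its derivatives of order at most $K$ are $O(|u(t,x_0)|^p)$. By Lemma \ref{lem:max}(b) and \eqref{eq:omega}, we get
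\begin{equation}\label{eq:moser}
\|F(u)\|_{H_h^{K-1}(Q)}+h\|F'(u)\|_{H_h^{K-1}(Q)}\les e^{-cp(|t|-r)^2}\big(|Q|^{1/2}+p\|u\|_{H_h^{K-1}(Q)}\big),
\end{equation}
where the term $F'(u)$ is treated in the same way.

If $\{t\}\times Q$ meets the complement of $\cN$, then $|u|\le1-c_2/4$ on $Q$. In that case \eqref{eq:moser} holds with the prefactor $e^{-cp}$.

We have $\|u\|_{H_h^K}\les1$ by \eqref{eq:lin} and \eqref{eq:boot}. Summing the squares over $Q$ gives
\[
\|F(u(t))\|_{H_h^{K-1}}\les p\,e^{-cp(|t|-r)^2}.
\]
The time integral of the right side is $O(p^{1/2})$. So \eqref{eq:energy} gives $[\phi]_K\les p^{-1/2}$. Both bounds are improved and $u$ stays bounded. A continuity argument proves existence and \eqref{eq:boot}.

\smallskip\noindent\textbf{The data after one period.}
We have $\cM_\Lam(\lambda\psi)=\cS_\Lam u_L+(\cR_\Lam\phi)[-R]$. Equivariance gives $u_L(0,0)=0$. By Lemma \ref{lem:free}, the first term is $O(h)$ in $\cH^{K_0}$ and $O(p^{D-1})$ in $\cH^K$. The second term is $\beta\Psi+o(1)$ in $\cH^{K_0}$, by Lemma \ref{lem:laplace} and $\hat\psi(-r,r\theta)=\nn(\theta)$. It is $O(p^{D/2})$ in $\cH^K$ by \eqref{eq:top}. This proves \eqref{eq:out}.
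\end{proof}

\section{Construction of the profile}\label{sec:profile}

The outgoing amplitude $\beta$ depends on the $p$-th power of the incoming amplitude $\lambda$. Formula \eqref{eq:lambda} solves this unstable relation backward, so that a fixed point argument applies.

\begin{prop}\label{prop:profile}
For every large odd $p$, there is an equivariant profile $U$ whose data have the form $\UU=\lambda\psi$, with $\psi\in\cK$ and $\lambda,\Lam$ as above. As $p\to\infty$,
\begin{equation}\label{eq:limits}
\|\psi-\Psi\|_{K_0}\to0,\qquad \lambda,\ \beta,\ \Lam/p\to1,\qquad r\to r_* .
\end{equation}
\end{prop}

\begin{proof}
The set $\cK\times[\frac12,2]$ is nonempty, convex, and compact in $\cH^{K_0}\times\R$. Consider
\[
(\psi,\beta)\longmapsto\big(\beta^{-1}\cM_{\Lam}(\lambda\psi),\ \lambda\big),\qquad\Lam=\Lam(\psi),\quad\lambda=\lambda(\psi,\beta).
\]
Equivariance is preserved by the flow. So, by \eqref{eq:out}, this map sends the set into itself. It is continuous by Lemma \ref{lem:max}(a), continuous dependence on the data, and the uniform $H^K$ bound.

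Schauder's theorem gives a fixed point. There $\beta=\lambda$, so $\UU=\lambda\psi$ satisfies $\cM_\Lam\UU=\UU$. By \eqref{eq:out}, we have $\|\psi-\Psi\|_{K_0}\to0$. The other limits follow from Lemma \ref{lem:max}(a) and \eqref{eq:lambda}. The Cauchy data match at $t=-R$ and $t=-R/\Lam$, so the rule $\cR_\Lam U=U$ extends the solution to $\cC\setminus\{0\}$.

It remains to prove smoothness. Suppose that $\UU\in\cH^s$ with $s\ge K$. Then $F(U)$ is bounded in $H^s$ over one period, so
\[
(1-\cS_\Lam)\UU=-(\cR_\Lam\EE F(U))[-R]\in\cH^{s+1}.
\]
Up to sign, $\cS_\Lam^n$ equals $\cS_{\Lam^n}$. By Lemma \ref{lem:free}, the series $\sum_n\cS_\Lam^n$ converges in operator norm on both $\cH^s$ and $\cH^{s+1}$. Hence $\UU\in\cH^{s+1}$, and induction finishes the proof.
\end{proof}

\section{The multipliers of the profile}\label{sec:spec}

In this section, perturbations are admissible and $\R^m$-valued. They need not be equivariant.

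\begin{prop}\label{prop:spec}
For the profiles of Proposition \ref{prop:profile},
\[
\|\Lam^{-1}\cL g-\cW g\|_*\le o(1)\|g\|_*\qquad\text{for all }g\in\cH^K .
\]
\end{prop}

\begin{proof}
Let $\|g\|_*=1$, and let $v$ solve $\Box v+F'(U)v=0$ with data $g$. Write $v=v_L+\varphi$, where $v_L$ is the free wave and $\varphi=-\EE(F'(U)v)$. Then
\[
\cL g=\cS_\Lam g+(\cR_\Lam\varphi)[-R].
\]
Put $Z=[\varphi]$, which is finite. We first show that $Z\les p$. Recall that
\begin{equation}\label{eq:Fprime}
F'(U)v=|U|^{p-1}\big(v+(p-1)(\hat U\cdot v)\hat U\big).
\end{equation}
In $\cN$, \eqref{eq:GN} gives $|(h\na)^j\varphi|\les p^{-7/5}Z$. Using \eqref{eq:lin} and \eqref{eq:logs}, we obtain for $j\le J$
\[
|\na^j(F'(U)v)|\les p^{j+1}(1+p^{-7/5}Z)\big(\mathbf 1_\cN e^{-c_1p\omega}+e^{-cp}\big).
\]
Lemma \ref{lem:kernel} then gives
\begin{equation}\label{eq:Z0}
[\varphi]_0\les p+p^{-2/5}Z .
\end{equation}

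For the top order, we use on each set $Q$ the product estimate
\[
\|F'(U)v\|_{H_h^{K-1}(Q)}\les\|F'(U)\|_{L^\infty(Q)}\|v\|_{H_h^{K-1}(Q)}+\|F'(U)\|_{H_h^{K-1}(Q)}\|v\|_{L^\infty(Q)} .
\]
We have $\|v\|_{H_h^{K-1}}\les1+Z$. Also $|v|\les1+p^{-3/2}Z$ in $\cN$, and $|v|\les1+Z$ everywhere. With \eqref{eq:moser} and its version outside $\cN$, summation gives
\[
\|F'(U)v\|_{H_h^{K-1}}\les e^{-cp(|t|-r)^2}\big(p(1+Z)+p^2(1+p^{-3/2}Z)\big).
\]
By \eqref{eq:energy}, $[\varphi]_K\les p^{1/2}+p^{-1/2}Z$. Combining this with \eqref{eq:Z0}, we get $Z\les p$ for large $p$.

Consequently $|(h\na)^j\varphi|\les p^{-2/5}$ in $\cN$ for $j\le J$. By \eqref{eq:lin}, \eqref{eq:logs}, and \eqref{eq:Fprime}, the function $f=p^{-1}F'(U)v$ satisfies \eqref{eq:source} with
\[
q=|u_L|^{-1}(\hat\psi\cdot v_L)\,\hat\psi .
\]
This $q$ is uniformly Lipschitz by \eqref{eq:lin}. By \eqref{eq:limits}, we have $q(-r,r\theta)=(\ev v_L)(\theta)\,\nn(\theta)+o(1)$. Lemma \ref{lem:laplace} gives
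\[
\|\Lam^{-1}(\cR_\Lam\varphi)[-R]-\cW g\|_{K_0}=o(1).
\]
The remaining terms are small. Indeed, \eqref{eq:top} gives $\|\Lam^{-1}(\cR_\Lam\varphi)[-R]\|_K\les p^{D/2}$, and we have $\|\cW g\|_K\les1$. Both are $o(p^D)$. Finally, $\|\Lam^{-1}\cS_\Lam g\|_*\les h$ by Lemma \ref{lem:free}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
We work on the complexified admissible subspace of $\cH^K$, with the norm $\|\cdot\|_*$. The maps $\ev$ and $\cJ$, between this space and $L^2(\Gamma)$, are bounded uniformly in $p$. The operators $\cW=\cJ\ev$ and $W=\ev\cJ$ have the same nonzero eigenvalues, with the same algebraic multiplicities, and
\[
(\zeta-\cW)^{-1}=\zeta^{-1}\big(1+\cJ(\zeta-W)^{-1}\ev\big).
\]
By Lemma \ref{lem:W}, this resolvent is bounded on the circle $|\zeta|=\varrho_0$, uniformly in $p$. By Proposition \ref{prop:spec}, for large $p$ this circle lies in the resolvent set of every operator on the segment from $\cW$ to $\Lam^{-1}\cL$. The Riesz projections onto the spectrum outside the circle vary continuously along the segment, so their rank is constant. It equals five.

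We now exhibit five eigenvectors. Let $e=(e_0,e')$, where $e'$ has no $z$-component and, in (S), is fixed by $\varsigma$. These vectors form a five-dimensional space. The data $(\pa_eU)[-R]$ are admissible and have multiplier $\Lam$. Their first components converge uniformly to
\[
\pa_e\Psi(-R,\cdot)=\cJ(e_0+e'\cdot\theta)(-R,\cdot).
\]
This function is nonzero when $e\ne0$. Otherwise, by analyticity, $\cJ(e_0+e'\cdot\theta)$ would vanish identically, whereas $W$ is the identity on these functions. So the five modes are linearly independent for large $p$. They therefore span the spectral subspace of $\cL$ for $|\mu|>\varrho_0\Lam$. This proves (P).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Theorem \ref{thm:profile}, it suffices to prove Theorem \ref{thm:lift}. From now on, $p$, $\Lam$, and $U$ are fixed, and all spaces consist of admissible functions. We write points of $\R^d$ as $(x,y)\in\R^D\times\R^{d-D}$. We regard $U$ as a profile in dimension $d$ that does not depend on $y$. The linearized period maps in dimensions $D$ and $d$ are denoted by $\cL_D$ and $\cL$.

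\smallskip\noindent\textbf{Idea.}
Let $g_i$ be an unstable mode that grows more slowly than translations. Then the perturbation $y_ig_i$ decays. Translating it in $y_i$ produces a multiple of $g_i$. So, for a solution that contains $y_ig_i$, moving the vertex of the cone adjusts the coefficient of $g_i$.

\subsection{The unstable subspace}

In any dimension $d$ and for any integer $s>d/2$, the operator $\cL-\cS_\Lam$ maps $\cH^s$ boundedly into $\cH^{s+1}$. This follows from the energy inequality and the smoothness of $U$. Hence it is compact on $\cH^s$. By Lemma \ref{lem:free}, $\cS_\Lam$ has spectral radius at most $\Lam^{-\alpha}<1$. So, for each $\varrho>\Lam^{-\alpha}$, the spectrum of $\cL$ in $|\mu|\ge\varrho$ consists of finitely many eigenvalues of finite algebraic multiplicity.

The corresponding generalized eigenvectors are smooth on the closed ball. Indeed, $\mu-\cS_\Lam$ is inverted on every $\cH^s$ by the same Neumann series, so the argument of Proposition \ref{prop:profile} applies along each Jordan chain. In particular, $N$ is finite.

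Let $g_1,\dots,g_N$ be a real basis of the spectral subspace of $\cL_D$ for $1\le|\mu|<\Lam$. Let $\mathcal T$ be the real span of the modes $(\pa_eU)[-R]$ in (P). Decompose
\[
\cH^d=E^u\oplus E^s,
\]
where $E^u$ is the spectral subspace of $\cL$ for $|\mu|\ge1$. Let $\Pi$ be the projection onto $E^u$.

\begin{lem}\label{lem:Eu}
We have $E^u=\operatorname{span}\{g_1,\dots,g_N\}+\mathcal T+\sum_iy_i\mathcal T$. Moreover, $y_ig_j\in E^s$ for all $i,j$.
\end{lem}

\begin{proof}
Suppose that $v$ solves the linearized equation and does not depend on $y$. Then $y_iv$ also solves it. The derivative $\pa_{y_i}$ commutes with the linearized equation. Hence, by \eqref{eq:R},
\begin{equation}\label{eq:comm}
\cL(y_ig)=\Lam^{-1}y_i\,\cL_Dg\ \text{ for $g$ independent of }y,\qquad \cL\,\pa_{y_i}=\Lam\,\pa_{y_i}\cL .
\end{equation}
The first identity shows that $y_i\mathcal T$ has multiplier $1$. It also shows that $y_i\operatorname{span}\{g_j\}$ is invariant, with multipliers of modulus less than $1$. This gives one inclusion and the last claim.

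Conversely, let $g$ be a generalized eigenvector with $|\mu|\ge1$. By \eqref{eq:comm}, each nonzero derivative $\pa_y^\gamma g$ is a generalized eigenvector with multiplier $\Lam^{|\gamma|}\mu$. The spectrum is bounded, so $g$ is a polynomial in $y$. If $|\gamma|$ is its degree, then $\pa_y^\gamma g$ does not depend on $y$, and so is a generalized eigenvector of $\cL_D$.

If the degree is zero, (P) places $g$ in the complex span of the $g_j$ and $\mathcal T$. If it is positive, (P) forces $\Lam^{|\gamma|}\mu=\Lam$. Then the degree is one, $\mu=1$, and each $\pa_{y_i}g$ lies in the complex span of $\mathcal T$. The difference $g-\sum_iy_i\pa_{y_i}g$ has degree zero and belongs to the same generalized eigenspace. This reduces us to the first case.
\end{proof}

\subsection{The stable manifold}

The nonlinearity is a polynomial and $H^d$ is an algebra. So $\cM_\Lam$ is defined and smooth near $\UU$ in $\cH^d$. Choose $\varrho<1$ larger than the spectral radius of $\cL$ on $E^s$. The strong stable manifold theorem gives a $C^1$ map $\gamma$, from a neighborhood of $0$ in $E^s$ to $E^u$, such that
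\begin{equation}\label{eq:stable}
\gamma(0)=0,\qquad D\gamma(0)=0,\qquad \big\|\cM_\Lam^n(\UU+g+\gamma(g))-\UU\big\|_d\le C\varrho^n .
\end{equation}
We recall Irwin's proof \cite{Irwin}. One applies the implicit function theorem to the equations
\[
\xi_{n+1}=\cM_\Lam(\UU+\xi_n)-\UU,\qquad(1-\Pi)\xi_0=g,
\]
in the space of sequences with norm $\sup_n\varrho^{-n}\|\xi_n\|_d$. Their linearization is invertible, because $\cL$ has no spectrum on $|\mu|=\varrho$. One then sets $\gamma(g)=\Pi\xi_0$.

The stable manifold is the zero set, near $\UU$, of the $C^1$ map
\[
\Theta(\ww)=\Pi(\ww-\UU)-\gamma\big((1-\Pi)(\ww-\UU)\big)\in E^u,\qquad D\Theta(\UU)=\Pi .
\]
If $\Theta(\ww)=0$, the solution $w$ with $w[-R]=\ww$ exists in $\cC_R\setminus\{0\}$, and $\cR_\Lam^nw\to U$ uniformly over one period. Since $U\ne0$ and $\Lam^{n\alpha}\to\infty$, the solution $w$ is unbounded.

\subsection{Transversality}

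Let $d\ge D+N$. Put $g_*=\sum_{i=1}^Ny_ig_i$, which lies in $E^s$ by Lemma \ref{lem:Eu}. For small $\varepsilon>0$, set
\[
\ww_\varepsilon=\UU+\varepsilon g_*+\gamma(\varepsilon g_*),\qquad\text{so that }\Theta(\ww_\varepsilon)=0 .
\]
The last term is $o(\varepsilon)$ in the finite-dimensional space $E^u$, whose elements are smooth. Therefore, as $\varepsilon\to0$,
\begin{equation}\label{eq:weps}
\ww_\varepsilon\to\UU,\qquad\varepsilon^{-1}\pa_{y_i}\ww_\varepsilon\to g_i\ \ (i\le N)\qquad\text{in }C^\infty(\overline{B_R}).
\end{equation}
Extend $\ww_\varepsilon$ to admissible data in $C_c^\infty(\R^d)^2$. Let $w_\varepsilon$ be the corresponding solution, defined for $t$ near $-R$.

Let $e$ run through a basis of the vectors allowed in (P), and let $\langle\cdot,\cdot\rangle$ be the Minkowski product. Consider the Killing fields
\begin{equation}\label{eq:killing}
\pa_{y_i}\ \ (i\le N),\qquad\pa_e,\qquad y_i\pa_e-\langle e,(t,x)\rangle\,\pa_{y_i}\ \ (i\le d-D).
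\end{equation}
Their flows preserve \eqref{eq:wave} and admissibility. For each such field $X$, the data $(Xw_\varepsilon)[-R]$ can be computed from $\ww_\varepsilon$ by means of the equation.

By \eqref{eq:weps}, for the last two families these data converge to $(\pa_eU)[-R]$ and $y_i(\pa_eU)[-R]$. For the first family, they converge to $g_i$ after division by $\varepsilon$. By Lemma \ref{lem:Eu}, these limits span $E^u$. Also $D\Theta(\ww_\varepsilon)\to\Pi$. Hence we may fix $\varepsilon>0$ such that
\begin{equation}\label{eq:onto}
\text{the vectors }D\Theta(\ww_\varepsilon)\,(Xw_\varepsilon)[-R],\text{ with $X$ in \eqref{eq:killing}, span }E^u .
\end{equation}
Let $\ww_*$ be the extended data for this $\varepsilon$, and let $B=B_{R+1}$.

\begin{proof}[Proof of Theorem \ref{thm:lift}]
We pose the data at $t=-R$. Let $\ww$ be admissible and close to $\ww_*$ in $H^s\times H^{s-1}(B)$, where $s=2d+3$. By the local theory and finite speed of propagation, there is $\tau>0$, independent of $\ww$, such that the solution $w$ exists in
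\[
\mathcal O=\{|t+R|\le\tau,\ |(x,y)|\le R+\tfrac12\}.
\]
It depends continuously on $\ww$ in $C^{d+2}(\mathcal O)$.

Enumerate the fields \eqref{eq:killing} as $X_j$. For a small parameter $b=(b_j)$, let $P_b$ be the Poincar\'e transformation given by the time-one flow of $\sum_jb_jX_j$. Define
\[
\Xi(\ww,b)=\Theta\big((w\circ P_b)[-R]\big)\in E^u .
\]
Both $\Xi$ and $\pa_b\Xi$ are continuous. We have $\Xi(\ww_*,0)=0$, and $\pa_b\Xi(\ww_*,0)$ is onto by \eqref{eq:onto}. By the implicit function theorem, for every $\ww$ close enough to $\ww_*$ there is a small $b$ with $\Xi(\ww,b)=0$.

Suppose that $w$ were defined for all $t\ge-R$. The set $P_b(\cC_R)$ is compact and lies in $\mathcal O\cup\{t\ge-R\}$. Then $w\circ P_b$ would be a bounded classical solution in $\cC_R$ whose data lie on the stable manifold. By uniqueness in the cone, it would coincide with the unbounded solution given by \eqref{eq:stable}. This is a contradiction, so $\ww$ blows up in finite time.
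\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Write $\ww_*=(w_0,w_1)$, and let $(v_0,v_1)$ be admissible $C_c^\infty$ data. For large $L$, consider
\[
\big(v_0+L^\alpha w_0(L\,\cdot),\ v_1+L^{\alpha+1}w_1(L\,\cdot)\big).
\]
These data converge to $(v_0,v_1)$ in $H^\nu\times H^{\nu-1}$ for $1\le\nu<s_c$. After rescaling, they become
\[
\ww_*+\big(L^{-\alpha}v_0(\cdot/L),\ L^{-\alpha-1}v_1(\cdot/L)\big),
\]
which converges to $\ww_*$ in $H^s\times H^{s-1}(B)$. So, by Theorem \ref{thm:main}, they are interior points of the blowup set for large $L$. This proves (a). The set in Theorem \ref{thm:main} is open and contains smooth compactly supported data, which proves (b).
\end{proof}

\appendix
\section{Some derivations and estimates}\label{app:est}

\subsection{Proof of Lemma \ref{lem:free}}

Extend $g$ to $\R^d$. The free wave $v_L$ is then bounded in $H^s\times H^{s-1}(\R^d)$ for $-R\le t\le0$. For $0\le j\le s$ and $\rho\le R$, we have
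\begin{equation}\label{eq:smallball}
\|f\|_{L^2(B_\rho)}\le C\rho^{d/2-j}\|f\|_{H^{s-j}(\R^d)} .
\end{equation}
This is trivial for $j\ge d/2$. For $j<d/2$, it follows from H\"older's inequality and the embedding $H^{s-j}\subset L^{d/j}$.

The norm of $\cS_\Lam g$ is bounded by a sum of terms
\[
\Lam^{-\alpha-j+d/2}\,\|\pa^jv_L(-R/\Lam)\|_{L^2(B_{R/\Lam})},\qquad j\le s,
\]
where $\pa^j$ contains at most one time derivative. So \eqref{eq:smallball} gives the first estimate. For the second, we apply \eqref{eq:smallball} with $(s-1,j-1)$ in place of $(s,j)$ when $j\ge1$. When $j=0$, we use $|v_L(X)|\le|X|\,\|\na_{t,x}v_L\|_\infty$. \qed

\subsection{Proof of Lemma \ref{lem:kernel}}

In this proof, constants are absolute unless stated otherwise. The operator $\EE$ commutes with $\na$. The exponentially small part of $f$ contributes at most $C(R)p^{C}e^{-cp}$, with the constant $c$ of the statement, which is negligible for large $p$. By \eqref{eq:kirch}, it remains to show that
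\begin{equation}\label{eq:Q}
\mathcal Q:=\frac1p\int_0^\infty(1+ps)^\kappa\int_{S^{D-1}}\big(\mathbf 1_\cN e^{-c_1p\omega}\big)(t-s,x+s\theta)\,d\theta\,ds\le C(1+p|t|)^{-3/2}.
\end{equation}
Let $\delta=|t|-|x|\ge0$, and let $\hat x=x/|x|$, chosen arbitrarily if $x=0$. On the support of the integrand, $r_*/2\le|t|+s\le2r_*$. We use the identity
\[
(|x|+s)^2-|x+s\theta|^2=|x|\,s\,|\theta-\hat x|^2 .
\]
Together with \eqref{eq:omega}, it gives, on that support,
\begin{equation}\label{eq:omlow}
\omega(t-s,x+s\theta)\ge c\big(\delta+|x|\,s\,|\theta-\hat x|^2+(|t|+s-r)^2+\dist(x+s\theta,r\Gamma)^2\big).
\end{equation}
The third term makes the integration in $s$ produce a factor $p^{-1/2}$.

\smallskip\noindent\textbf{Case 1: $|t|\ge r_*/10$.}
We may assume $|t|\le2r_*$. If $\delta\ge r_*/20$, then $\mathcal Q$ is exponentially small. Otherwise $|x|\ge r_*/20$, and the second term in \eqref{eq:omlow} bounds the angular integral by $C(1+ps)^{-\kappa}$. Thus $\mathcal Q\le Cp^{-3/2}$, which is \eqref{eq:Q}.

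\smallskip\noindent\textbf{Case 2: $|t|<r_*/10$.}
Now $s\asymp1$ and $s\ge4|x|$. The change of variables $\theta'=(x+s\theta)/|x+s\theta|$ has Jacobian comparable to $1$, and $|\theta'-\hat x|\le|\theta-\hat x|$. Let $\bar\theta$ be a point of $\Gamma$ nearest to $\theta'$. Since $|x|\le C$, the second and fourth terms in \eqref{eq:omlow} together dominate
\[
c\big(|x|\,|\bar\theta-\hat x|^2+|\theta'-\bar\theta|^2\big).
\]
The set $\Gamma$ has dimension $3$ and codimension $D-4$ in the sphere. In tubular coordinates, the angular integral is therefore at most
\[
C(1+p|x|)^{-3/2}\,p^{-(D-4)/2}.
\]
The powers of $p$ add up to $-1+\kappa-\frac12-\frac{D-4}2=0$. We conclude that
\[
\mathcal Q\le Ce^{-cp\delta}(1+p|x|)^{-3/2}\le C(1+p|t|)^{-3/2}. \qed
\]

\end{document}
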